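\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Cum}{Cum}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
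\numberwithin{equation}{section}

\begin{document}

\title[Multiple mixing with an order-independent rate]
{Multiple mixing with an order-independent rate and sharp fractional
estimates for semisimple actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a semisimple Lie group act on a probability space with a strong spectral
gap. We prove that a split Cartan subgroup, of any rank, is exponentially
mixing of all orders with an explicit rate and an explicit H\"older exponent,
neither of which depends on the order $n$. The best explicit rate known
before, due to Z.~J.~Wang, is proportional to $1/(n-1)$. In real rank at most
two, the full order-two rate persists at every order. For observables of mean
zero and subgroups of rank $\ell$, the optimal rate has order of magnitude
exactly $n^{1/\ell}$. These results follow from the decay of joint cumulants
in the diameter of the configuration.

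The analytic input is a fractional cohomological equation solved with optimal
regularity. It also reduces the Sobolev orders in Wang's order-two theorem to
the least possible ones, and removes all neutral derivatives.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

For a one-parameter diagonal flow, the earliest of $n$ well-separated times is
far from all the others, and one application of order-two mixing splits it
off. In higher rank this argument fails: well-separated points of a Cartan
subgroup can be crowded together when seen through any single root. The known
exponents for $n$-fold mixing of such actions \cite{BEG,Wang} accordingly
deteriorate as $n$ grows.

We show that the deterioration does not occur. Along a fixed root, every gap
between consecutive times produces a gain, and these gains can be multiplied.
The total gain then depends only on the distance between the two extreme
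times. To multiply the gains we construct, for an arbitrary action, a norm
which is contracted by the flow and on which H\"older functions act as bounded
multipliers.

\subsection{Setting and mixing}\label{sec:setting}
Throughout, $G$ is a connected semisimple Lie group with finite center and no
compact factors, $A$ is a connected split Cartan subgroup, and $\Phi$ is the
set of non-multipliable roots, viewed as positive characters of $A$. We
consider a unitary representation $(\pi,\cH)$, $\cH\neq0$, with a \emph{strong
spectral gap}: no simple factor of $G$ has almost invariant vectors. In
statements about multiple correlations, $G$ acts by measure-preserving
transformations of a standard probability space $(\cX,\varrho)$, we put
$\pi(g)f=f\circ g^{-1}$, and $\cH=L^2_0(\cX)$.

Each $\theta\in\Phi$ determines a subgroup $H_\theta$ with Lie algebra
$\mathfrak{sl}(2,k_\theta)$, $k_\theta\in\{\RR,\CC\}$. Let $\gamma_\theta>0$
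be the optimal decay exponent of $\pi|_{H_\theta}$ (see
Section~\ref{sec:lie}). We call a family $r=(r_\theta)_{\theta\in\Phi}$
\emph{admissible} if it is invariant under the Weyl group and
$0<r_\theta<\gamma_\theta$. The main example is
$r_\theta=\gamma_\theta-\epsilon$. Define two norms on $A$ by
\[
 |a|_r=\max_{\theta\in\Phi}r_\theta\log\theta(a),\qquad
 \norm{a}_r=\max_{\cS}\sum_{\theta\in\cS}r_\theta\log\theta(a),
\]
where $\cS$ runs over the strongly orthogonal subsets of $\Phi$. Put
\[
 r_{\max}=\max_\theta r_\theta,\qquad r(\cS)=\sum_{\theta\in\cS}r_\theta,
 \qquad p(r)=\max_{\cS}r(\cS).
\]
The estimates of \cite{Wang} are stated in terms of
$\eta_\epsilon(\cS,a)=\prod_{\theta\in\cS}\theta(a^+)^{-(\gamma_\theta-\epsilon)}$,
where $\cS$ consists of positive roots and $a^+$ is the dominant Weyl
conjugate of $a$. For $r=\gamma-\epsilon$ the definitions give
\begin{equation}\label{eq:dictionary}
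 e^{-\norm{a}_r}\le\eta_\epsilon(\cS,a),\qquad
 e^{-|a|_r}\le\eta_\epsilon(\cS,a)^{1/|\cS|}.
\end{equation}
We write $\norm{\cdot}_{H,s}$ for the Sobolev norm along a subgroup $H$, and
$\norm{\cdot}_{C^s}$ for the H\"older norm along $G$-orbits. An admissible $r$
is fixed from now on.

\subsection{Main results}

\subsubsection{Order-two decay with optimal regularity}
Let $H_{+,a}$ and $H_{-,a}$ be the strong unstable and strong stable subgroups
of $a\in A$.

\begin{theorem}\label{th:A}
For all $a\in A$ and all vectors for which the right side is finite,
\[
 |\langle\pi(a)\psi,\xi\rangle|\le C e^{-\norm{a}_r}\,
 \norm{\psi}_{H_{+,a},\,p(r)}\,\norm{\xi}_{H_{-,a},\,p(r)}.
\]
\end{theorem}
Theorem~\ref{th:two} gives a finer version and shows that its Sobolev orders
cannot be lowered.

\begin{remark}
In \cite[Theorem 6.1]{Wang}, the vector $\xi$ is differentiated along the
\emph{weak} stable directions, to order $\gamma_\theta+2+\epsilon$ for each
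real root of $\cS$ and $1+\epsilon$ for each complex root. Here the cost is
$\gamma_\theta-\epsilon$ per root, and no neutral derivative is taken.
\end{remark}

\subsubsection{Higher-order mixing}

\begin{theorem}\label{th:B}
Let $s>2r_{\max}$. For all $n\ge2$, $a_1,\dots,a_n\in A$ and
$f_1,\dots,f_n\in C^s$,
\[
 \Big|\int_\cX\prod_{i=1}^n\pi(a_i)f_i\,d\varrho
 -\prod_{i=1}^n\int_\cX f_i\,d\varrho\Big|
 \le C_n\,e^{-\min_{i\ne j}|a_ia_j^{-1}|_r}\prod_{i=1}^n\norm{f_i}_{C^s}.
\]
If $G$ has real rank at most two, $r=\gamma-\epsilon$ and $s>2p(r)$, the same
holds with $\norm{\cdot}_r$ in place of $|\cdot|_r$.
\end{theorem}
This is contained in Theorem~\ref{th:mix}. Corollary~\ref{cor:nonsplit}
extends it to non-split abelian subgroups.

\begin{remark}
The bound in \cite[Theorem 8.1]{Wang} is
$\max_{i\neq j}\eta_\epsilon(\cS,a_ia_j^{-1})^{1/((n-1)|\cS|)}$. By
\eqref{eq:dictionary}, Theorem~\ref{th:B} removes the factor $n-1$ for every
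$G$, and removes the whole denominator in real rank two. For example, every
ergodic action of $SL(m,\RR)$, $m\ge3$, has $\gamma_\theta=\frac12$
(Remark~\ref{re:tempered}). For Lipschitz observables the error is then
\[
 O_{n,\epsilon}\Big(\max_{i\ne j}\norm{\Ad(a_ia_j^{-1})}^{-\frac12+\epsilon}\Big)
 \qquad\text{for every }n.
\]
\end{remark}

For $n\ge4$, correlations need not decay in the \emph{largest} of the mutual
distances \cite[Theorem 7.1]{Wang}. Joint cumulants, defined in
\eqref{eq:cum}, do.

\begin{theorem}\label{th:C}
Let $s>2r_{\max}$. There is $C$, independent of $n$, such that
\[
 \big|\Cum\big(\pi(a_1)f_1,\dots,\pi(a_n)f_n\big)\big|
 \le C^n n!\;e^{-\max_{i,j}|a_ia_j^{-1}|_r}\prod_{i=1}^n\norm{f_i}_{C^s}.
\]
If $s>2p(r)$, one may replace $|\cdot|_r$ by $\norm{\cdot}_r$ when $n\le3$,
and also when the $a_i$ lie on a line.
\end{theorem}
See Theorem~\ref{th:cum}. For triple correlations of mean-zero functions this
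gives the bound $\min_{i,j}\eta_\epsilon(\cS,a_ia_j^{-1})$. In \cite{Wang} that
quantity appears to the power $\frac12$ in rank one and $\frac1{2|\cS|}$ in
higher rank.

For mean-zero observables the rate in fact increases with $n$. Let
$\Lambda\le A$ be a closed subgroup whose logarithm spans a space of dimension
$\ell\ge1$, and fix $s>2r_{\max}$. Let $\delta_n(\Lambda)$ be the supremum of
those $\delta$ for which there is a constant $C$ with
\begin{equation}\label{eq:deltan}
 \Big|\int_\cX\prod_{i=1}^n\pi(a_i)f_i\,d\varrho\Big|
 \le C e^{-\delta\min_{i\ne j}|a_ia_j^{-1}|_r}\prod_{i=1}^n\norm{f_i}_{C^s}
\end{equation}
for all $a_i\in\Lambda$ and all $f_i\in C^s$ of mean zero.

\begin{theorem}\label{th:D}
There is $C$ such that
$\frac13n^{1/\ell}\le\delta_n(\Lambda)\le Cn^{1/\ell}$ for all $n\ge2$.
\end{theorem}

\subsection{The fractional-cohomological mechanism}
Let $|U_\theta|$ and $|V_\theta|$ be the square roots of the Laplacians along
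the root groups of $\theta$ and $-\theta$ in $H_\theta$. The equation below,
and its use for order-two mixing, come from \cite{WangNil,Wang}. What we add
is the scale-invariant estimate.

\begin{theorem}\label{th:E}
Let $\cS$ be strongly orthogonal and let $\xi$ lie in the domain of
$\prod_{\theta\in\cS}|V_\theta|^{r_\theta}$. Then the equation
$\prod_{\theta\in\cS}|U_\theta|^{r_\theta}\omega=\xi$ has a unique solution
$\omega\in\cH$, and
\[
 \norm{\omega}\le C\Big\|\prod_{\theta\in\cS}|V_\theta|^{r_\theta}\xi\Big\|.
\]
\end{theorem}

The underlying rank-one estimate, Proposition~\ref{pr:edge}, even \emph{gains}
a derivative in the neutral direction. This gain is what allows the estimate
to be iterated arbitrarily often at a fixed regularity.

\subsection{Background and comparison with previous results}

\subsubsection{History}
\emph{Qualitative mixing.} Mozes \cite{Mozes} proved that mixing actions of
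$G$ are mixing of all orders. A positive answer to Rokhlin's question for a
single transformation has recently been announced \cite{OAI}. Both statements
are qualitative.

\emph{Order two.} Decay of matrix coefficients is classical; see
\cite{CHH,HT,KS,Oh}. Strongly orthogonal systems were used by Oh \cite{Oh} to
obtain uniform bounds. Wang \cite{Wang} obtained the rate $\eta_\epsilon$ with
explicit partial Sobolev norms.

\emph{Higher orders.} Konstantoulas \cite{Kon} estimated multiple correlations
along Cartan subgroups on a dense class of functions. Bj\"orklund, Einsiedler
and Gorodnik \cite{BEG} proved exponential mixing of all orders on homogeneous
spaces, with an exponent depending on $n$. The cumulant bounds of \cite{BG}
inherit this dependence. Wang's exponent is independent of $n$ for rank-one
subgroups and proportional to $1/(n-1)$ in higher rank.

\subsubsection{What is new, and what remains open}
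We know of no earlier order-independent exponent for Cartan actions of higher
rank. Theorems~\ref{th:C} and \ref{th:D}, and the optimal regularity in
Theorems~\ref{th:A} and \ref{th:E}, also appear to be new in this generality.

There are three limitations. Like \cite{Wang}, and unlike \cite{BEG}, we treat
abelian subgroups rather than arbitrary tuples in $G$. When $G$ has real rank
at least three and $n\ge4$, we do not know whether $\norm{\cdot}_r$ can always
replace $|\cdot|_r$ in Theorem~\ref{th:B}. Finally, our H\"older cost
$2r_\theta$ per root is less than $1$ for a real root, but for a complex root
it can exceed Wang's $1+\epsilon$. Proposition~\ref{pr:sharp} shows that this
cost is necessary for decay in the diameter.

\subsection{Comparison with previous methods}
Several ideas used below are borrowed. Treating the Casimir equation as a
differential equation along the diagonal flow goes back to Harish-Chandra, and
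was applied to dynamics by Ratner \cite{Ratner} and Burger \cite{Burger}. The
classical horocycle equation was solved by Flaminio and Forni \cite{FF}.
Spectral cutoffs along a unipotent direction are due to Howe (see \cite{HT}),
and we use their smoothing property as in \cite{Wang}. For a single discrete
series representation, Theorem~\ref{th:E} amounts to Pitt's inequality for a
Hankel transform; see \cite{Beckner,GIT}.

Our anisotropic norm is modelled on Dolgopyat's norm
$\norm{h}_\infty+\norm{h'}_\infty/|b|$ \cite{Dol}, and on the spaces of
Liverani \cite{Liv} and Tsujii \cite{Tsujii} for contact Anosov flows on
compact manifolds. A representation-theoretic construction for hyperbolic
surfaces is given by Faure \cite{Faure}. Our norm is defined from the group
alone, and needs neither compactness nor a smooth structure on $\cX$.

Multiplying the gains by means of centered moments, also called Boolean
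cumulants, is Statulevi\v{c}ius's method for Markov chains \cite{SS}. For the
combinatorics see also \cite{AHLV}.

\subsection{Proof strategy}
Let $X,U,V$ be an $\mathfrak{sl}_2$-triple. In an irreducible representation,
$U^bV^b$ is a polynomial in $X$. Conjugation by a power of $|U|$ shifts the
argument of this polynomial, and a suitable shift makes it invertible.
Inverting it bounds the spectral mass of a vector near $U=0$, with a gain of
one $X$-derivative. This yields Theorems~\ref{th:E} and \ref{th:A}.

We then introduce a positive operator $W$ with
\[
 \norm{Wg}\asymp\norm{\langle U\rangle^{-1}g}
 +\norm{\langle X\rangle^{-1}\langle U\rangle^{-1}Vg}.
\]
Commutator identities show that smooth functions are multipliers for this norm.
The estimate near $U=0$ shows that the flow contracts
$\norm{W^{r_\theta}g}$ at the rate $r_\theta$ on $L^2_0$. A Boolean cumulant is
a matrix coefficient of an alternating product of multipliers and projections
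onto $L_0^2$, so it is bounded by the product of all the gains. Ordinary
cumulants and moments are recovered combinatorially.

\section{Notations and preparative steps}

\subsection{Basic notations}
Hilbert spaces are separable. Constants $C,c>0$ may depend on $G$, on the
numbers $\gamma_\theta$, and on the fixed exponents. They do not depend on $n$
unless this is indicated. We write $x_+=\max\{x,0\}$ and
$\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$.

\subsection{Lie preliminaries}\label{sec:lie}
As in \cite{Oh,Wang}, fix a connected semisimple subgroup $G_0\supset A$ with
root system $\Phi$ whose simple factors are split over $\RR$ or complex. Let
$H_\theta=H_{-\theta}$ be generated by the root groups $u_{\pm\theta}$ of
$G_0$. It has finite center. Identify $\Lie(H_\theta)$ with
$\mathfrak{sl}(2,k_\theta)$ so that $\Ad(a)$, $a\in A$, fixes the diagonal and
multiplies the upper and lower corners by $\theta(a)$ and $\theta(a)^{-1}$.
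Put $a_{\theta,t}=\exp\diag(t/2,-t/2)\in A$, so that
$\theta(a_{\theta,t})=e^t$.

The number $\gamma_\theta$ is the supremum of those $\sigma$ such that
\begin{equation}\label{eq:gamma}
 |\langle\pi(a_{\theta,t})v,v\rangle|\le C_ve^{-\sigma|t|}\qquad(t\in\RR)
\end{equation}
for every $H_\theta$-smooth $v\in\cH$. This is the normalization of
\cite{Wang}. It is Weyl invariant, and the strong spectral gap gives
$\gamma_\theta>0$ \cite{KS,KM}. We use the gap only through this positivity.

A nonempty set $\cS\subset\Phi$ is \emph{strongly orthogonal} if, in additive
notation, $\theta\pm\theta'\notin\Phi\cup\{0\}$ for distinct
$\theta,\theta'\in\cS$. Roots of either sign are allowed. The groups
$H_\theta$, $\theta\in\cS$, then commute. We put
\[
 H(\cS)=\prod_{\theta\in\cS}H_\theta,\qquad
 u(\pm\cS)=\prod_{\theta\in\cS}u_{\pm\theta},\qquad
 a_{\cS,t}=\prod_{\theta\in\cS}a_{\theta,t}.
\]
If $\cS$ attains the maximum defining $\norm{a}_r$, then $\theta(a)\ge1$ for
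all $\theta\in\cS$, since otherwise a change of sign would increase the sum.

\subsection{H\"older norms}
Let $H\le G$ be a connected Lie subgroup and $f\in L^\infty(\cX)$. We define
$\norm{f}_{H,C^s}$ as the $C^s$ norm of the map $Y\mapsto\pi(\exp Y)f$ from a
fixed small ball in $\Lie(H)$ to $L^\infty(\cX)$. We omit $H$ when $H=G$. These
norms satisfy the usual interpolation inequalities, as well as
$\norm{f}_{H,C^s}\le C\norm{f}_{C^s}$ and
\begin{equation}\label{eq:translate}
 \norm{\pi(g)f}_{C^s}\le C\norm{\Ad(g^{-1})}^s\norm{f}_{C^s}.
\end{equation}
If $s>0$ and $\norm{f}_{H,C^s}\le1$, there is a dyadic decomposition
\begin{equation}\label{eq:dyadic}
 f=\sum_{j\ge0}f^{[j]}\ \text{ in }L^\infty,\qquad
 \norm{f^{[j]}}_{H,C^m}\le C_m2^{j(m-s)}\quad(m=0,1,2,\dots).
\end{equation}
To obtain it, choose a smooth $\phi$ supported in the ball, with integral one
and vanishing moments of orders $1,\dots,\lceil s\rceil$. Set
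$F_j=\int\phi(Y)\pi(\exp2^{-j}Y)f\,dY$. Taylor's formula gives
$\norm{f-F_j}_\infty\le C2^{-js}$ and $\norm{F_j}_{H,C^m}\le C_m2^{j(m-s)}$
for $m>s$. Take $f^{[0]}=F_0$ and $f^{[j]}=F_j-F_{j-1}$, and interpolate for
the remaining $m$.

\section{Preliminaries on unitary representation theory}

\subsection{Sobolev spaces}
For a unitary representation of a Lie group $H$ and $s\in\RR$, put
$\norm{v}_{H,s}=\norm{(1+\Delta_H)^{s/2}v}$, where $\Delta_H=-\sum Y_i^2$ for a
basis $(Y_i)$ of $\Lie(H)$. For $s\ge0$ this norm dominates, up to a constant,
the corresponding norm for a Lie subgroup. The $H$-smooth vectors form a core
for the normal operators defined by the enveloping algebra of an abelian
subgroup \cite{Poulsen}.

\subsection{Functional calculus}
A \emph{weight} is a positive injective self-adjoint operator. For weights
$\sA,\sB$ and a bounded operator $M$, the statement
$\norm{\sA M\sB^{-1}}\le K$ means that $M\Dom\sB\subset\Dom\sA$ and
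$\norm{\sA Mg}\le K\norm{\sB g}$. In that case $\sA M\sB^{-1}$ denotes the
bounded extension. The Heinz inequality \cite{Kato} states that
\begin{equation}\label{eq:heinz}
 \norm{\sA^\sigma M\sB^{-\sigma}}\le\norm{M}^{1-\sigma}\norm{\sA M\sB^{-1}}^\sigma,
 \qquad0\le\sigma\le1.
\end{equation}

\begin{lemma}\label{le:schur}
Let $\sA,\sB$ be weights, $\varepsilon>0$ and $0<\sigma<\sigma'$. Suppose that
\[
 \norm{\one_{[\lambda,\infty)}(\sA)\one_{(0,\mu]}(\sB)}
 \le K(\varepsilon\mu/\lambda)^{\sigma'}\qquad\text{for all }\lambda,\mu>0.
\]
Then $\norm{\sA^\sigma\sB^{-\sigma}}\le C_{K,\sigma,\sigma'}\,\varepsilon^\sigma$.
\end{lemma}

\begin{proof}
Replacing $\sB$ by $\varepsilon\sB$, assume $\varepsilon=1$. Let $E_i$ and $F_i$
be the spectral projections of $\sA$ and $\sB$ on $[e^i,e^{i+1})$, $i\in\ZZ$.
Then
\[
 \norm{\sA^\sigma E_iF_j\sB^{-\sigma}}
 \le Ce^{\sigma(i-j)}\min\{1,e^{-\sigma'(i-j)}\}.
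\]
The right side is a summable function of $i-j$. Young's inequality on
$\ell^2(\ZZ)$ finishes the proof.
\end{proof}

\begin{lemma}\label{le:product}
Let $\mathcal M_1,\dots,\mathcal M_l$ be mutually commuting von Neumann
algebras, and let $\sA_j,\sB_j$ be weights affiliated with $\mathcal M_j$.
Define $\sA=\prod\sA_j$ and $\sB=\prod\sB_j$ by joint functional calculus.
\begin{enumerate}
\item If $M_0$ is bounded and $M_j=\sA_jM_{j-1}\sB_j^{-1}$ is bounded for
$j=1,\dots,l$, then $\sA M_0\sB^{-1}=M_l$.
\item If $Q$ is an orthogonal projection commuting with every $\mathcal M_j$,
then $\norm{\sA Q\sB^{-1}}\le\prod_j\norm{\sA_jQ\sB_j^{-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E=\prod_j\one_{[1/N,N]}(\sA_j)$ and $F=\prod_j\one_{[1/N',N']}(\sB_j)$.
Commuting the bounded factors gives $EM_lF=(\sA E)M_0(\sB^{-1}F)$. Apply this
to $\sB g$ with $g\in\Dom\sB$, let $N'\to\infty$, and then let $N\to\infty$.
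This proves (1). In (2), the operator $T_j=\sA_jQ\sB_j^{-1}$ satisfies
$T_j=T_jQ$ and commutes with $\mathcal M_i$ for $i\ne j$. Hence $M_0=Q$ gives
$M_j=T_1\cdots T_j$.
\end{proof}

\section{Representation theory of $SL(2,k)$}\label{sec:sl2}

\subsection{Notations}
Let $P$ be a connected Lie group with Lie algebra $\mathfrak{sl}(2,k)$, and put
$d=\dim_\RR k$. Let $(\rho,\cK)$ be a unitary representation of $P$, with space
of smooth vectors $\cK^\infty$. Put
\[
 X_0=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\quad
 U_0=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
 V_0=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
 a_t=\exp tX_0,\quad u_x=\exp xU_0 .
\]
Define $\gamma(\rho)$ as in \eqref{eq:gamma}. For $Z_0\in\mathfrak{sl}(2,k)$ set
\[
 Z=\partial_z\big|_{z=0}\,\rho(\exp zZ_0),\qquad z\in k,
\]
where $\partial_z$ is the ordinary derivative if $k=\RR$ and the holomorphic
(Wirtinger) derivative if $k=\CC$. The map $Z_0\mapsto Z$ is a $k$-linear
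homomorphism of Lie algebras. We obtain normal operators $X,U,V$ with core
$\cK^\infty$, on which
\[
 [X,U]=U,\qquad[X,V]=-V,\qquad[U,V]=2X .
\]
Conjugation by $\rho(a_t)$ fixes $X$ and sends $U,V$ to $e^tU,e^{-t}V$. For
$P=H_\theta$ we write $U_\theta,V_\theta$. This fixes the normalization of
$|U_\theta|$ and $|V_\theta|$.

If $k=\RR$, then $X$ is skew-adjoint. If $k=\CC$, then
$\exp(4\pi\mathrm iX_0)=1$. In both cases
\begin{equation}\label{eq:specX}
 \operatorname{spec}X\subset\tfrac14\ZZ+\mathrm i\RR .
\end{equation}
We shall use the bounded operators
\[
 R=(X-\tfrac18)^{-1},\qquad L_\beta=\langle e^\beta U\rangle^{-1},\qquad
 L=L_0,\qquad E(\lambda)=\one_{[0,\lambda]}(|U|).
\]
The spectrum of $U$ lies in $\Xi=\mathrm i\RR$ if $k=\RR$, and in $\Xi=\CC$ if
$k=\CC$. For functions of $\zeta\in\Xi$, let $\partial=\partial/\partial\zeta$,
let $\cE=\zeta\partial$, and put
\[
 [\phi]=\sup|\phi|+\sup_{\zeta\ne0}|\zeta||\nabla\phi(\zeta)|.
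\]
Fix a smooth radial $\chi:\Xi\to[0,1]$ with $\chi=1$ for $|\zeta|\le1$ and
$\chi=0$ for $|\zeta|\ge2$.

\subsection{Commutation relations}

\begin{lemma}\label{le:comm}
\begin{enumerate}
\item The operators $L_\beta^{\pm1}$ preserve $\cK^\infty$. If $\phi$ is a
Schwartz function, then $\phi(U)$ is bounded for $\norm{\cdot}_{P,m}$ for every
integer $m\ge0$, and on $\cK^\infty$
\begin{equation}\label{eq:commV}
 [V,\phi(U)]=-2X(\partial\phi)(U)+(\zeta\partial^2\phi)(U).
\end{equation}
\item Let $\phi$ be $C^1$ away from $0$ with $[\phi]<\infty$, and put
$\cE\phi(0)=0$. Then $\phi(U)$ preserves $\Dom X$, we have
$[X,\phi(U)]=(\cE\phi)(U)$, and
\begin{equation}\label{eq:R}
 \norm{R\phi(U)y}\le C[\phi]\,\norm{Ry}\qquad(y\in\cK).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (2). For $z\in k$ we have
$\rho(\exp zX_0)\phi(U)=\phi(e^zU)\rho(\exp zX_0)$. On $\Dom X$ this can be
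differentiated at $z=0$ by dominated convergence, which gives the commutator.
It follows that $R\phi(U)=\big(\phi(U)-R(\cE\phi)(U)\big)R$, and this proves
\eqref{eq:R}.

For (1), note that $\rho(u_x)=e_x(U)$, where $e_x(\zeta)=e^{x\zeta}$ if $k=\RR$
and $e_x(\zeta)=e^{x\zeta-\overline{x\zeta}}$ if $k=\CC$. In both cases
$\partial e_x=xe_x$. By Fourier inversion, $\phi(U)$ and $L_\beta$ are
integrals of $\rho(u_x)$ against kernels with finite moments of all orders.
Since $\Ad(u_x)$ is polynomial in $x$, they are bounded on each Sobolev space.
Also $L_\beta^{-1}=(1+e^{2\beta}U^*U)L_\beta$. Finally, integrating
$V\rho(u_x)=\rho(u_x)(V-2xX-x^2U)$ gives
$[V,\phi(U)]=-2(\partial\phi)(U)X-(\zeta\partial^2\phi)(U)$. Moving $X$ to the
left by (2) gives \eqref{eq:commV}.
\end{proof}

\subsection{Smooth vectors near the spectral edge}
The next lemma is qualitative. Uniform constants will come from the Casimir
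operator.

\begin{lemma}\label{le:soft}
Suppose $\gamma(\rho)>0$.
\begin{enumerate}
\item In a direct integral decomposition of $\rho$ into irreducible
representations $\rho_z$, we have $\gamma(\rho_z)\ge\gamma(\rho)$ for almost
every $z$.
\item The operators $U$ and $V$ are injective, and
$\cK^\infty\subset\Dom|U|^{-\sigma}$ for $0<\sigma<\gamma(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<\sigma'<\gamma(\rho)$. By polarization and the uniform boundedness
principle for bilinear maps on Fr\'echet spaces, there are $C$ and an integer
$m\geq 0$ such that
\begin{equation}\label{eq:ubp}
 \norm{(1+\Delta_P)^{-m/2}\rho(a_t)(1+\Delta_P)^{-m/2}}\le Ce^{-\sigma'|t|}.
\end{equation}
These operators are decomposable. So \eqref{eq:ubp} holds in almost every
component for all rational $t$, and by continuity for all $t$. Letting
$\sigma'$ increase to $\gamma(\rho)$ along a sequence proves (1).

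Let $w\in\cK^\infty$ and $v_t=\chi(U)\rho(a_{-t})w$ for $t\ge0$. Then
$\norm{v_t}\ge\norm{E(e^{-t})w}$. By \eqref{eq:ubp}, Lemma~\ref{le:comm}(1)
and duality, $\norm{v_t}_{P,-m}=O(e^{-\sigma't})$.

Let $D$ be in the enveloping algebra. Write $\chi(U)$ as an integral of
$\rho(u_x)$ and apply the Poincar\'e--Birkhoff--Witt theorem to
$\Ad(u_{-x})D$. This gives a finite sum $D\chi(U)=\sum\phi_i(U)D_i$, with
$\phi_i$ Schwartz and $D_i$ in the enveloping algebra of $kX_0+kV_0$. Since
$\Ad(a_t)D_i$ stays bounded for $t\ge0$, we get $\norm{v_t}_{P,N}=O(1)$ for
every $N$. By interpolation,
\[
 \norm{E(e^{-t})w}\le\norm{v_t}_{P,-m}^{N/(N+m)}\norm{v_t}_{P,N}^{m/(N+m)}
 =O\big(e^{-\sigma'tN/(N+m)}\big).
\]
Thus $U$ is injective, and so is $V$, which is unitarily conjugate to $-U$.
Choosing $\sigma'N/(N+m)>\sigma$ and summing dyadically gives
$w\in\Dom|U|^{-\sigma}$.
\end{proof}

\subsection{Representations arising from actions}

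\begin{lemma}\label{le:half}
If $\cH=L^2_0(\cX)\ne0$, then $\gamma_\theta\le\frac12\dim_\RR k_\theta$. In
particular $r_\theta<1$ for every admissible $r$.
\end{lemma}

\begin{proof}
Suppose not. The Haar density of $P=H_\theta$ in Cartan coordinates is
$(\sinh t)^d$. By Lemma~\ref{le:soft}(1), $\pi|_P$ is then a sum of discrete
series representations. This forces $k_\theta=\RR$. These representations have
no vector fixed by the maximal compact subgroup of $P$, which therefore acts
ergodically on $\cX$.

Let $f\neq0$ be an extreme weight vector of a summand. Then $|f|$ is constant,
and $Yf=0$, where $Y$ is the raising or the lowering operator. Hence
$\bar Y\bar f=0$ and $0=\bar Y(f\bar f)=\bar f\,\bar Yf$. So $f$ is annihilated
by both $Y$ and $\bar Y$, and is $P$-invariant. This is a contradiction.
\end{proof}

\begin{remark}\label{re:tempered}
Suppose $H_\theta$ lies in a subgroup of $G_0$ generated by root groups and
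locally isomorphic to $SL(3,k_\theta)$. Then $\pi|_{H_\theta}$ is tempered, by
Howe's argument with $SL(2,k)\ltimes k^2$ \cite{HT,Oh}. For actions, equality
then holds in Lemma~\ref{le:half}. This applies to all roots of $SL(m,\RR)$,
$m\ge3$, and to the long roots in type $G_2$.
\end{remark}

\section{Multiple fractional equations with optimal regularity}

\subsection{Main result}
We keep the notation of Section~\ref{sec:sl2}. Theorem~\ref{th:E}, and later
the higher-order results, rest on the following estimate.

\begin{proposition}\label{pr:edge}
Let $0<\sigma<\gamma\le\gamma(\rho)$ and let $b>\sigma$ be an integer. For all
$w\in\cK^\infty$ and $0<\lambda\le1$,
\[
 \norm{E(\lambda)w}\le C_{\sigma,\gamma,b}\,\lambda^\sigma
 \big(\norm{Lw}+\norm{RLV^bw}\big).
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{pr:edge}}
All operators in the statement are decomposable. By Lemma~\ref{le:soft}(1) we
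may assume that $\rho$ is irreducible, provided the constant depends only on
$\sigma,\gamma,b$.

\emph{Step 1: the Casimir equation.} The central element $X^2-X+UV$ acts on
$\cK^\infty$ as a scalar. Thus $UV=-(X-x_1)(X-x_2)$ for some $x_1,x_2\in\CC$
with $x_1+x_2=1$. Since $UX=(X-1)U$, induction gives
\begin{equation}\label{eq:casimir}
 U^bV^b=p(X),\qquad p(x)=(-1)^b\prod_{j=0}^{b-1}(x-x_1-j)(x-x_2-j).
\end{equation}

\emph{Step 2: choice of a shift.} Fix $\sigma'$ with
$\sigma<\sigma'<\min\{\gamma,b\}$. The set
$\{\operatorname{Re}x_1,\operatorname{Re}x_2\}+\frac14\ZZ$ has at most two
points in any interval of length less than $\frac14$. So there is
$\tau\in[\sigma,\sigma']$ such that $\tau/d$ has distance at least $\delta$
from this set, where $\delta>0$ depends only on $\sigma'-\sigma$. Put
$q(x)=p(x+\tau/d)$.

By \eqref{eq:specX}, every linear factor of $q$ has modulus at least $\delta$
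on $\operatorname{spec}X$. The two factors with $j=0$ add up to
$2x+2\tau/d-1$, so one of them has modulus at least $|x+\tau/d-\frac12|$.
Therefore
\begin{equation}\label{eq:q}
 |q(x)|\ge c(1+|x|),\qquad|q^{(j)}(x)|\le C|q(x)|
 \qquad(x\in\operatorname{spec}X,\ j\ge1),
\end{equation}
with constants independent of $x_1$ and $x_2$.

\emph{Step 3: conjugation by $|U|^{-\tau}$.} By Lemma~\ref{le:soft}(2),
$y=|U|^{-\tau}w$ is defined. Apply Lemma~\ref{le:comm}(2) to
$\phi_\varepsilon(\zeta)=(\varepsilon+|\zeta|^2)^{-\tau/2}$. Both
$\phi_\varepsilon$ and $\cE\phi_\varepsilon$ are dominated by
$C|\zeta|^{-\tau}$, and $\cE\phi_\varepsilon\to-(\tau/d)|\zeta|^{-\tau}$ as
$\varepsilon\to0$. Since $w,Xw\in\Dom|U|^{-\tau}$ and $X$ is closed, we obtain
$y\in\Dom X$ and $(X+\tau/d)y=|U|^{-\tau}Xw$. By iteration, $y$ lies in the
domain of every power of $X$, and \eqref{eq:casimir} gives
\[
 q(X)y=|U|^{-\tau}U^bV^bw .
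\]

\emph{Step 4: localization and inversion.} Repeated use of
$\phi(U)X=X\phi(U)-(\cE\phi)(U)$ gives
\[
 \chi(U)q(X)y=\sum_{j=0}^{2b}\frac{(-1)^j}{j!}q^{(j)}(X)(\cE^j\chi)(U)y .
\]
Put $\phi(\zeta)=\chi(\zeta)|\zeta|^{-\tau}\zeta^b\langle\zeta\rangle$. Then
$[\phi]\le C$ because $\tau<b$, and
\[
 \chi(U)y=q(X)^{-1}\phi(U)LV^bw
 -\sum_{j=1}^{2b}\frac{(-1)^j}{j!}\,\frac{q^{(j)}}{q}(X)\,(\cE^j\chi)(U)y .
\]
By \eqref{eq:q} and \eqref{eq:R}, the first term has norm at most
$C\norm{RLV^bw}$. For $j\ge1$ the function $\cE^j\chi$ is supported in
$1\le|\zeta|\le2$, so the sum has norm at most $C\norm{Lw}$. Finally,
\[
 \norm{E(\lambda)w}\le\lambda^\tau\norm{\chi(U)y}\le\lambda^\sigma\norm{\chi(U)y}
 \qquad(0<\lambda\le1).
\]
This proves the proposition. \qed

\subsection{Proof of Theorem~\ref{th:E}}
Fix $\theta\in\cS$, take $\rho=\pi|_{H_\theta}$, and choose
$r_\theta<\sigma<\gamma_\theta$ and an integer $b>\sigma$. Since $\cK^\infty$
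is a core for $V^b$, Proposition~\ref{pr:edge} gives
\[
 \norm{E(\lambda)w}\le C\lambda^\sigma\big(\norm w+\norm{V^bw}\big)
 \qquad(w\in\Dom V^b).
\]
This is trivially true for $\lambda>1$ as well. Hence
$\norm{E(\lambda)\one_{(0,1]}(|V|)}\le C\lambda^\sigma$. Conjugating by
$\rho(a_t)$, we obtain the uncertainty principle
\[
 \norm{\one_{(0,\lambda]}(|U|)\,\one_{(0,\mu]}(|V|)}\le C(\lambda\mu)^\sigma
 \qquad(\lambda,\mu>0).
\]
Lemma~\ref{le:schur}, with $\sA=|U|^{-1}$ and $\sB=|V|$, shows that
$|U_\theta|^{-r_\theta}|V_\theta|^{-r_\theta}$ is bounded. The algebras
$\pi(H_\theta)''$, $\theta\in\cS$, commute. So Lemma~\ref{le:product}(2) with
$Q=1$ shows that $\omega=\prod|U_\theta|^{-r_\theta}\xi$ is defined and
satisfies the stated bound. It is unique because each $U_\theta$ is injective.
\qed

\begin{remark}
For a complex root, the Type II equation of \cite[Theorem 5.2(1)]{Wang} uses
the two real directions of $u_\theta$ separately. To recover that form, split
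$\omega$ by spectral projections according to which of the two coordinates
$\zeta_1,\zeta_2$ has the larger modulus. Where $|\zeta_i|$ is the larger one,
the multiplier $|\zeta|^{r_\theta}/|\zeta_i|^{r_\theta}$ is bounded.
\end{remark}

\section{Exponential order-two mixing}

\subsection{Main result}
For a strongly orthogonal set $\cS$, put
$\mathbf U=\prod_{\theta\in\cS}|U_\theta|^{r_\theta}$ and
$\mathbf V=\prod_{\theta\in\cS}|V_\theta|^{r_\theta}$.

\begin{theorem}\label{th:two}
For all $a\in A$, $\psi\in\Dom\mathbf U$ and $\xi\in\Dom\mathbf V$,
\[
 |\langle\pi(a)\psi,\xi\rangle|
 \le C\prod_{\theta\in\cS}\theta(a)^{-r_\theta}\,\norm{\mathbf U\psi}\norm{\mathbf V\xi}
 \le C'\prod_{\theta\in\cS}\theta(a)^{-r_\theta}\,
 \norm{\psi}_{u(\cS),r(\cS)}\norm{\xi}_{u(-\cS),r(\cS)}.
\]
Conversely, suppose that the same decay holds with the norms
$\norm{\psi}_{H(\cS),s_1}\norm{\xi}_{H(\cS),s_2}$, where $s_1,s_2\ge0$. Then
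$s_1,s_2\ge r(\cS)$.
\end{theorem}

By the definition of $\gamma_\theta$, the estimate for $\cS=\{\theta\}$ is
false for every exponent larger than $\gamma_\theta$.

\subsection{Proof of Theorems~\ref{th:two} and \ref{th:A}}
The first step follows \cite{Wang}. By Theorem~\ref{th:E}, $\xi=\mathbf U\omega$
with $\norm\omega\le C\norm{\mathbf V\xi}$. Hence
\[
 \langle\pi(a)\psi,\xi\rangle=\langle\mathbf U\pi(a)\psi,\omega\rangle
 =\prod_{\theta\in\cS}\theta(a)^{-r_\theta}\,\langle\pi(a)\mathbf U\psi,\omega\rangle .
\]
This gives the first inequality. The second follows from the spectral theorem
for the abelian groups $u(\pm\cS)$.

For the converse, let $v$ be a smooth unit vector and $t\ge0$. We have
$\norm{\pi(a_{\cS,\pm t})v}_{H(\cS),s}=O(e^{st})$ for integers $s\geq0$, and by
interpolation for all $s\ge0$. Taking $\psi=v$, $\xi=\pi(a_{\cS,t})v$ and
$a=a_{\cS,t}$ gives $1=O(e^{(s_2-r(\cS))t})$. So $s_2\ge r(\cS)$. The pair
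$\psi=\pi(a_{\cS,-t})v$, $\xi=v$ gives $s_1\ge r(\cS)$.

Theorem~\ref{th:A} is trivial for $a=1$. Otherwise choose $\cS$ attaining
$\norm a_r$ and discard the roots with $\theta(a)=1$. Then
$u(\pm\cS)\subset H_{\pm,a}$ and $r(\cS)\le p(r)$. Only finitely many subgroups
occur, so the constant is uniform in $a$. \qed

\section{Anisotropic weights}\label{sec:weights}

\subsection{Notations}
Let $(\rho,\cK)$ be a unitary representation of $P$, now allowed to have fixed
vectors. Let $Q$ be the projection onto the orthogonal complement of the fixed
vectors, and put $\gamma=\gamma(\rho|_{Q\cK})$. For $\beta\le\alpha$ consider
the quadratic form
\begin{equation}\label{eq:form}
 g\longmapsto\norm{L_\beta g}^2+e^{-2\alpha}\norm{RL_\beta Vg}^2,
 \qquad g\in\cK^\infty .
\end{equation}
It is closable. Indeed, suppose $g_j\to0$ and $RL_\beta Vg_j\to y$. For smooth
$v$ we have
$\langle y,(X-\frac18)^*v\rangle=\lim\langle g_j,V^*L_\beta v\rangle=0$, and
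the vectors $(X-\frac18)^*v$ are dense. So $y=0$.

Let $W_{\alpha,\beta}$ be the positive self-adjoint operator with core
$\cK^\infty$ for which \eqref{eq:form} equals $\norm{W_{\alpha,\beta}g}^2$. It
is injective because $L_\beta$ is. It commutes with every unitary operator that
commutes with $\rho(P)$, so it is affiliated with $\rho(P)''$. From the
definition,
\begin{equation}\label{eq:cov}
 W_{\alpha,\beta}v=v\ \text{ for $P$-fixed }v,\qquad
 \rho(a_t)W_{\alpha,\beta}\rho(a_{-t})=W_{\alpha+t,\beta+t}.
\end{equation}
Call a bounded operator $M$ \emph{smooth} if $h\mapsto\rho(h)M\rho(h)^{-1}$ is
$C^\infty$ in operator norm. Let $\norm M_{(m)}$ be the largest norm of its
derivatives of order at most $m$ at the identity, taken along a fixed basis of
$\Lie(P)$. Smooth operators preserve $\cK^\infty$.

\subsection{Main result}

\begin{proposition}\label{pr:weights}
Let $0<\sigma<\min\{1,\gamma\}$. The following hold with constants depending
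only on $\sigma$ and $\gamma$.
\begin{enumerate}
\item If $\beta\le0\le\alpha$ and $M$ is smooth, then
\[
 \norm{W_{\alpha,\beta}^\sigma MW_{\alpha,\beta}^{-\sigma}}
 \le C\norm M^{1-\sigma}\norm M_{(2)}^\sigma .
\]
\item If $\beta\le\alpha$, $\beta'\le\alpha'$, $\alpha\le\alpha'$ and
$\beta\le\beta'$, then
\[
 \norm{W_{\alpha',\beta'}^\sigma QW_{\alpha,\beta}^{-\sigma}}
 \le Ce^{-\sigma(\beta'-\alpha)_+}.
\]
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition~\ref{pr:weights}: multipliers}
We compute on $\cK^\infty$. Since
$\norm{L_\beta^{-1}g}^2=\norm g^2+e^{2\beta}\norm{Ug}^2$ and $\beta\le0$, the
Leibniz rule gives $\norm{L_\beta^{-1}M^*L_\beta}\le C\norm M_{(1)}$. By
duality, $\widetilde M=L_\beta ML_\beta^{-1}$ satisfies
$\norm{\widetilde M}\le C\norm M_{(1)}$.

By Lemma~\ref{le:comm}(2), $[X,L_\beta]=TL_\beta$, where $T=-(1-L_\beta^2)/d$
has norm at most one. Hence
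\[
 [X,\widetilde M]=T\widetilde M-\widetilde MT+\widetilde{[X,M]}
\]
has norm at most $C\norm M_{(2)}$. The identity
$R\widetilde M=(\widetilde M-R[X,\widetilde M])R$ holds on the dense subspace
$(X-\frac18)\cK^\infty$. So $\norm{R\widetilde My}\le C\norm M_{(2)}\norm{Ry}$
for all $y$. Now
\[
 L_\beta Mg=\widetilde ML_\beta g,\qquad
 RL_\beta VMg=R\widetilde ML_\beta Vg+R\,\widetilde{[V,M]}\,L_\beta g .
\]
As $e^{-\alpha}\le1$, we get
$\norm{W_{\alpha,\beta}Mg}\le C\norm M_{(2)}\norm{W_{\alpha,\beta}g}$. This
extends from the core to the whole domain, and \eqref{eq:heinz} gives (1).

\subsection{Proof of Proposition~\ref{pr:weights}: contraction}

\emph{Step 1: monotonicity.} For $\beta\le\beta'$ we have
$L_{\beta'}=\phi(U)L_\beta$, where
$\phi=\langle e^\beta\zeta\rangle/\langle e^{\beta'}\zeta\rangle$ satisfies
$[\phi]\le3$. By \eqref{eq:R},
\begin{equation}\label{eq:mono0}
 \norm{RL_{\beta'}y}\le C\norm{RL_\beta y}.
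\end{equation}
Together with \eqref{eq:heinz}, this gives
\begin{equation}\label{eq:mono}
 \norm{W_{\alpha',\beta'}^\sigma W_{\alpha,\beta}^{-\sigma}}\le C
 \qquad(\alpha\le\alpha',\ \beta\le\beta').
\end{equation}
Since $Q$ commutes with the weights, (2) follows when $\beta'\le\alpha$. When
$\beta'>\alpha$, we pass through the parameters
\[
 (\alpha,\beta)\to(\alpha,\alpha)\to(\beta',\beta')\to(\alpha',\beta').
\]
The first and last passages are covered by \eqref{eq:mono}. Write
$W=W_{0,0}$. By \eqref{eq:cov}, it remains to prove that
$\norm{W_{t,t}^\sigma W^{-\sigma}}\le Ce^{-\sigma t}$ on $Q\cK$ for $t\ge0$.

Assume from now on that $Q=1$, and fix $\sigma<\nu<\min\{1,\gamma\}$. Let $g$
be smooth with $\norm g\le1$ and $\norm{Wg}\le\mu$. Put $g_t=\rho(a_{-t})g$ and
$\varepsilon=\mu e^{-t}$. By Lemma~\ref{le:schur}, \eqref{eq:cov} and the core
property, it suffices to show that
\begin{equation}\label{eq:weak}
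 \norm{\one_{[\lambda,\infty)}(W)g_t}\le C(\varepsilon/\lambda)^\nu
 \qquad(\lambda>0).
\end{equation}
The conjugation relations and \eqref{eq:mono0} give, for every $t\ge0$,
\begin{equation}\label{eq:gt}
 \norm{E(\lambda)g_t}=\norm{E(e^{-t}\lambda)g},\qquad
 \norm{RLVg_t}=e^{-t}\norm{RL_tVg}\le C\mu e^{-t}.
\end{equation}

\emph{Step 2: the spectral distribution of $g$.} We claim that
\begin{equation}\label{eq:dist}
 \norm{E(\lambda)g}\le C(\lambda\mu)^\nu\qquad(\lambda>0).
\end{equation}
We may assume $\lambda\mu\le1$. There are three cases.
\begin{itemize}
\item If $\lambda\ge1$, then
$\norm{E(\lambda)g}\le2\lambda\norm{Lg}\le2\lambda\mu$.
\item If $\lambda<1$ and $\mu\le1$, then Proposition~\ref{pr:edge} with $b=1$
gives $\norm{E(\lambda)g}\le C\lambda^\nu\mu$.
\item If $\mu=e^\tau>1$, apply that proposition to $g_\tau$. By \eqref{eq:gt},
\[
 \norm{E(\lambda)g}=\norm{E(\lambda\mu)g_\tau}
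 \le C(\lambda\mu)^\nu\big(1+\norm{RLVg_\tau}\big)\le C(\lambda\mu)^\nu .
\]
\end{itemize}
This proves \eqref{eq:dist}. Using \eqref{eq:gt} again, and summing dyadically
with $\nu<1$, we obtain for $\kappa\ge1$
\begin{equation}\label{eq:sums}
 \norm{E(\kappa)g_t}\le C(\kappa\varepsilon)^\nu,\qquad
 \norm{L(1-E(\kappa))g_t}\le C\kappa^{\nu-1}\varepsilon^\nu,\qquad
 \norm{RLVg_t}\le C\varepsilon .
\end{equation}

\emph{Step 3: proof of \eqref{eq:weak}.} We may assume $\varepsilon\le\lambda$.
If $\lambda\ge1$, then \eqref{eq:sums} with $\kappa=1$ gives
\[
 \norm{\one_{[\lambda,\infty)}(W)g_t}\le\lambda^{-1}\norm{Wg_t}
 \le C\lambda^{-1}(\varepsilon^\nu+\varepsilon)\le C(\varepsilon/\lambda)^\nu .
\]
If $\lambda<1$, put $\phi(\zeta)=\chi(\lambda\zeta)$ and $y=(1-\phi(U))g_t$. By
\eqref{eq:sums},
\[
 \norm{g_t-y}\le C(\varepsilon/\lambda)^\nu,\qquad
 \norm{Ly}\le C\lambda(\varepsilon/\lambda)^\nu .
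\]
By \eqref{eq:commV},
\[
 Vy=(1-\phi(U))Vg_t+2X(\partial\phi)(U)g_t-(\zeta\partial^2\phi)(U)g_t .
\]
Here $[1-\phi]\le C$, and
$|\partial\phi|+|\zeta\partial^2\phi|\le C\lambda\one_{\{|\zeta|\le2/\lambda\}}$.
Moreover $RLX$ is bounded, by \eqref{eq:R}. Hence \eqref{eq:R} and
\eqref{eq:sums} give
\[
 \norm{RLVy}\le C\norm{RLVg_t}+C\lambda\norm{E(2/\lambda)g_t}
 \le C\varepsilon+C\lambda(\varepsilon/\lambda)^\nu
 \le C\lambda(\varepsilon/\lambda)^\nu .
\]
Therefore
\[
 \norm{\one_{[\lambda,\infty)}(W)g_t}\le\norm{g_t-y}+\lambda^{-1}\norm{Wy}
 \le C(\varepsilon/\lambda)^\nu .
\]
This proves \eqref{eq:weak} and the proposition. \qed

\section{Higher order exponential mixing}

\subsection{Main results}
In this section $\pi$ acts on $L^2(\cX)$, $Q$ is the projection onto
$L^2_0(\cX)$, and $M_h$ is multiplication by $h$. The \emph{Boolean cumulant}
and the \emph{cumulant} of $h_1,\dots,h_n\in L^\infty(\cX)$ are
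\begin{align}
 \mathfrak b(h_1,\dots,h_n)&=\langle M_{h_n}QM_{h_{n-1}}Q\cdots QM_{h_1}1,1\rangle,\notag\\
 \Cum(h_1,\dots,h_n)&=\sum_{\mathcal P}(-1)^{|\mathcal P|-1}(|\mathcal P|-1)!
 \prod_{I\in\mathcal P}\int_\cX\prod_{i\in I}h_i\,d\varrho,\label{eq:cum}
\end{align}
where $\mathcal P$ runs over the partitions of $\{1,\dots,n\}$. The cumulant is
symmetric. For $n\geq2$ it is unchanged when constants are added to the $h_i$.
M\"obius inversion gives
\begin{equation}\label{eq:moments}
 \int_\cX\prod_{i=1}^nh_i\,d\varrho
 =\sum_{\mathcal P}\prod_{I\in\mathcal P}\Cum(h_i:i\in I).
\end{equation}
Throughout, $a_i\in A$ and $h_i=\pi(a_i)f_i$. All our upper bounds follow from
the next theorem.

\begin{theorem}\label{th:boolean}
Let $\cS$ be strongly orthogonal and $s>2r(\cS)$. Put
$t_i^\theta=\log\theta(a_i)$. There is $C$, independent of $n\geq1$, such that
\[
 |\mathfrak b(h_1,\dots,h_n)|\le C^n
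 \exp\Big(-\sum_{\theta\in\cS}r_\theta\sum_{j=1}^{n-1}
 \big(\min_{i>j}t_i^\theta-\max_{i\le j}t_i^\theta\big)_+\Big)
 \prod_{i=1}^n\norm{f_i}_{H(\cS),C^s}.
\]
\end{theorem}

\begin{theorem}\label{th:cum}
Let $n\ge2$.
\begin{enumerate}
\item If $s>2r_{\max}$, then
\[
 |\Cum(h_1,\dots,h_n)|\le C^nn!\,e^{-\max_{i,j}|a_ia_j^{-1}|_r}\prod_i\norm{f_i}_{C^s}.
\]
\item If $s>2p(r)$, the same holds with $\norm{\cdot}_r$ in place of
$|\cdot|_r$, provided that $n\le3$ or that the points $\log a_i$ are collinear.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:mix}
Let $n\ge2$ and $\mathfrak e=\big|\int\prod_ih_i-\prod_i\int f_i\big|$.
\begin{enumerate}
\item If $s>2r_{\max}$, then
$\mathfrak e\le C_ne^{-\min_{i\ne j}|a_ia_j^{-1}|_r}\prod_i\norm{f_i}_{C^s}$.
\item If moreover all $f_i$ have mean zero and the $\log a_i$ lie in a subspace
of dimension $\ell\geq1$, the exponent in {\rm(1)} may be multiplied by
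$\frac13n^{1/\ell}$.
\item If $s>2p(r)$, then
$\mathfrak e\le C_ne^{-\min_{i\ne j}\norm{a_ia_j^{-1}}_r}\prod_i\norm{f_i}_{C^s}$
in each of the following cases:
\begin{enumerate}
\item $n\le3$;
\item the $\log a_i$ are collinear;
\item $\dim A=2$, where in type $G_2$ we assume that $r$ is no larger on the
short roots than on the long roots.
\end{enumerate}
\end{enumerate}
\end{theorem}

The assumption in type $G_2$ holds for $r=\gamma-\epsilon$, by
Lemma~\ref{le:half} and Remark~\ref{re:tempered}.

\begin{corollary}\label{cor:nonsplit}
Let $\mathcal Z\le G$ be abelian. Suppose that $z=s_zw_z$ for $z\in\mathcal Z$,
where $z\mapsto s_z\in A$ is a homomorphism and
$\norm{\Ad(w_z^{-1})}\le C(1+|s_z|_r)^N$ for some $N$. Then
Theorems~\ref{th:cum} and \ref{th:mix} hold for $h_i=\pi(z_i)f_i$ and
$a_i=s_{z_i}$, with constants depending on $n$ and $\mathcal Z$.
\end{corollary}

This covers the essentially semisimple subgroups of \cite[Section 2.2]{Wang}.

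\begin{proposition}\label{pr:sharp}
For $n=3$, Theorem~\ref{th:boolean} is false for every $s<2r(\cS)$, and
Theorem~\ref{th:cum}(1) is false for every $s<2r_\theta$ with $\theta$ a long
root.
\end{proposition}

\subsection{Proof of Theorem~\ref{th:boolean}}
Let $W^\theta_{\alpha,\beta}$ be the weights of Section~\ref{sec:weights} for
$H_\theta$ acting on $L^2(\cX)$. The $H_\theta$-fixed vectors are the
constants, and $r_\theta<\min\{1,\gamma_\theta\}$ by Lemma~\ref{le:half}. So
Proposition~\ref{pr:weights} applies with $\sigma=r_\theta$. An element
$a\in A$ acts on $\Lie(H_\theta)$ as $a_{\theta,\log\theta(a)}$ does. Hence
conjugation by $\pi(a)$ shifts both parameters of $W^\theta$ by
$\log\theta(a)$.

\begin{lemma}\label{le:mult}
Let $\mathbf W=\prod_{\theta\in\cS}(W^\theta_{\alpha_\theta,\beta_\theta})^{r_\theta}$,
where $\beta_\theta\le\log\theta(a)\le\alpha_\theta$ for all $\theta\in\cS$. If
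$s>2r(\cS)$, then
\[
 \norm{\mathbf WM_{\pi(a)f}\mathbf W^{-1}}\le C\norm f_{H(\cS),C^s},
\]
uniformly in $a$ and in the parameters.
\end{lemma}

\begin{proof}
After conjugating by $\pi(a)$ we may assume $a=1$. Normalize
$\norm f_{H(\cS),C^s}=1$. Write $\cS=\{\theta_1,\dots,\theta_l\}$ and
$r_i=r_{\theta_i}$, and let $\sA_i$ be the $i$-th factor of $\mathbf W$. Fix a
term $f^{[j]}$ of \eqref{eq:dyadic} and put $N=2^j$. Define $T_0=M_{f^{[j]}}$
and $T_i=\sA_iT_{i-1}\sA_i^{-1}$.

We claim that $T_i$ is bounded, that it is smooth for
$H_{\theta_{i+1}}\cdots H_{\theta_l}$, and that its derivatives of order
$m\ge0$ along this group have norm at most
\[
 C_mN^{m-s+2(r_1+\dots+r_i)} .
\]
For $i=0$ this is \eqref{eq:dyadic}. By Proposition~\ref{pr:weights}(1), the
linear map $T\mapsto\sA_iT\sA_i^{-1}$ is continuous from the norm
$\norm{\cdot}_{(2)}$ of $H_{\theta_i}$ to the operator norm. It commutes with
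conjugation by the later factors, and hence with any derivative $D$ along them.
Thus
\[
 \norm{DT_i}\le C\norm{DT_{i-1}}^{1-r_i}\norm{DT_{i-1}}_{(2)}^{r_i},
\]
and the claim follows by induction.

By Lemma~\ref{le:product}(1),
$\norm{\mathbf WM_{f^{[j]}}\mathbf W^{-1}}\le C2^{j(2r(\cS)-s)}$. These bounds
are summable in $j$, and $\mathbf W$ is closed. The lemma follows.
\end{proof}

For $1\le j\le n$ put
\[
 \alpha_j^\theta=\max_{i\le j}t_i^\theta,\qquad
 \beta_j^\theta=\min_{i\ge j}t_i^\theta,\qquad
 \mathbf W_j=\prod_{\theta\in\cS}
 \big(W^\theta_{\alpha_j^\theta,\beta_j^\theta}\big)^{r_\theta}.
\]
Then $\beta_j^\theta\le t_j^\theta\le\alpha_j^\theta$, so Lemma~\ref{le:mult}
gives
\[
 \norm{\mathbf W_jM_{h_j}\mathbf W_j^{-1}}\le C\norm{f_j}_{H(\cS),C^s}.
\]
Both $\alpha_j^\theta$ and $\beta_j^\theta$ are nondecreasing in $j$. By
Proposition~\ref{pr:weights}(2) and Lemma~\ref{le:product}(2),
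\[
 \norm{\mathbf W_{j+1}Q\mathbf W_j^{-1}}
 \le C\exp\Big(-\sum_{\theta\in\cS}r_\theta(\beta_{j+1}^\theta-\alpha_j^\theta)_+\Big).
\]
Let $g_1=M_{h_1}1$ and $g_{j+1}=M_{h_{j+1}}Qg_j$. By \eqref{eq:cov},
$\mathbf W_j1=1$ for all $j$. So $g_j\in\Dom\mathbf W_j$, and
$\norm{\mathbf W_ng_n}$ is at most the product of the $2n-1$ bounds above.
Finally,
\[
 |\mathfrak b(h_1,\dots,h_n)|=|\langle g_n,1\rangle|
 =|\langle\mathbf W_ng_n,1\rangle|\le\norm{\mathbf W_ng_n}.
\]
This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{th:cum}}
For nonempty $J\subset\{1,\dots,n\}$, let $\mathfrak b_J$ be the Boolean
cumulant of $(h_i)_{i\in J}$, with the indices in increasing order. Say that
$J$ \emph{straddles} $j$ if $\min J\le j<\max J$. The following fact is known
\cite{SS,AHLV}; we include a short proof.

\begin{lemma}\label{le:comb}
We have
$\Cum(h_1,\dots,h_n)=\sum_{\mathcal Q}c_{\mathcal Q}\prod_{J\in\mathcal Q}\mathfrak b_J$
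with $\sum|c_{\mathcal Q}|\le4^nn!$. The sum is over those partitions
$\mathcal Q$ of $\{1,\dots,n\}$ in which every $j\in\{1,\dots,n-1\}$ is
straddled by some block.
\end{lemma}

\begin{proof}
Let $m_I=\int\prod_{i\in I}h_i$. Insert $1=Q+(1-Q)$ between consecutive
multiplication operators. This gives $m_I=\sum\prod_J\mathfrak b_J$, summed
over the $2^{|I|-1}$ partitions of $I$ into blocks that are consecutive in $I$.
Substitute this into \eqref{eq:cum}, treating the $\mathfrak b_J$ as
indeterminates. We obtain an expansion over all partitions $\mathcal Q$, with
$\sum|c_{\mathcal Q}|\le2^n\sum_{\mathcal P}|\mathcal P|!\le4^nn!$.

Fix $j<n$ and set $\mathfrak b_J=0$ for every $J$ straddling $j$. Then
$m_I=m_{I\cap[1,j]}\,m_{I\cap(j,n]}$, where $m_\emptyset=1$. The expression
\eqref{eq:cum} is the coefficient of $y_1\cdots y_n$ in
$\log\sum_Im_I\prod_{i\in I}y_i$. This logarithm is now a series in
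$y_1,\dots,y_j$ plus a series in $y_{j+1},\dots,y_n$, so the coefficient
vanishes identically. Hence $c_{\mathcal Q}=0$ whenever no block of
$\mathcal Q$ straddles $j$.
\end{proof}

Suppose that $t_1^\theta\le\dots\le t_n^\theta$ for all $\theta\in\cS$, and
that $s>2r(\cS)$. The sum over $j$ in Theorem~\ref{th:boolean} then telescopes,
and
\[
 |\mathfrak b_J|\le C^{|J|}
 \exp\Big(-\sum_{\theta\in\cS}r_\theta(t^\theta_{\max J}-t^\theta_{\min J})\Big)
 \prod_{i\in J}\norm{f_i}_{C^s}.
\]
For each $\mathcal Q$ in Lemma~\ref{le:comb}, the intervals
$[t^\theta_{\min J},t^\theta_{\max J}]$, $J\in\mathcal Q$, cover
$[t_1^\theta,t_n^\theta]$. Therefore
\begin{equation}\label{eq:chain}
 |\Cum(h_1,\dots,h_n)|\le C^nn!\prod_{\theta\in\cS}\theta(a_na_1^{-1})^{-r_\theta}
 \prod_{i=1}^n\norm{f_i}_{C^s}.
\end{equation}

For (1), choose a root $\theta$ attaining $\max_{i,j}|a_ia_j^{-1}|_r$. Relabel
the points so that $t_i^\theta$ is nondecreasing, and apply \eqref{eq:chain}
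with $\cS=\{\theta\}$.

If the $\log a_i$ are collinear, label them in order along the line and choose
$\cS$ attaining $\norm{a_na_1^{-1}}_r$. Then $t_i^\theta$ is nondecreasing for
every $\theta\in\cS$, and \eqref{eq:chain} gives (2). This includes $n=2$.

For $n=3$ we may assume that the $f_i$ have mean zero. Then
\[
 \Cum(h_1,h_2,h_3)=\int h_1h_2h_3=\mathfrak b(h_1,h_2,h_3).
\]
Label the points so that $\norm{a_3a_1^{-1}}_r$ is the largest distance, and
choose $\cS$ attaining it. For each $\theta\in\cS$ we have $t_1\le t_3$, where
$t_i=t_i^\theta$. Whether $t_2$ lies below, inside or above $[t_1,t_3]$,
\[
 (\min\{t_2,t_3\}-t_1)_++(t_3-\max\{t_1,t_2\})_+=t_3-t_1 .
\]
So Theorem~\ref{th:boolean} gives (2). \qed

\subsection{Proof of Theorem~\ref{th:mix} and Corollary~\ref{cor:nonsplit}}
In \eqref{eq:moments}, the partition into singletons contributes
$\prod\int f_i$. Every other partition has a block with at least two elements.
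Theorem~\ref{th:cum}(1) therefore gives (1). In the same way,
Theorem~\ref{th:cum}(2) gives (3a) and (3b).

For (2), put $D=\min_{i\ne j}|a_ia_j^{-1}|_r$, which we may assume positive.
Only partitions without singletons contribute. Let $I$ be a block and let
$D_I\ge D$ be its diameter for $|\cdot|_r$. The open balls of radius $D/2$
about the points $\log a_i$, $i\in I$, are disjoint and lie in a ball of radius
$\frac32D_I$. Comparing $\ell$-dimensional volumes gives
$D_I\ge\frac13|I|^{1/\ell}D$. Since $\sum_I|I|^{1/\ell}\ge n^{1/\ell}$, we
obtain (2) by applying Theorem~\ref{th:cum}(1) to every block.

For (3c), blocks of size two or three are handled by Theorem~\ref{th:cum}(2).
Larger blocks are handled by Theorem~\ref{th:cum}(1) and the following lemma.

\begin{lemma}
Under the hypotheses of {\rm(3c)}, any four points of $A$ satisfy
\[
 \min_{i\ne j}\norm{a_ia_j^{-1}}_r\le T:=\max_{i,j}|a_ia_j^{-1}|_r .
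\]
\end{lemma}

\begin{proof}
Strongly orthogonal roots are orthogonal. So in type $A_2$ the two norms
coincide.

In types $A_1\times A_1$ and $B_2$ there is, up to signs, exactly one strongly
orthogonal pair $\{\theta,\theta'\}$. Put $x=r_\theta\log\theta$ and
$y=r_{\theta'}\log\theta'$. Then $\norm a_r=\max\{|a|_r,|x(a)|+|y(a)|\}$. After
a translation, the four points satisfy $|x|,|y|\le T/2$. In the coordinates
$u=x+y$, $v=x-y$, they lie in the region $|u|+|v|\le T$, and
$|x|+|y|=\max\{|u|,|v|\}$.

Suppose that all six distances exceed $T$ in this last norm. The part of the
region in a closed quadrant has diameter $T$, so each closed quadrant contains
exactly one point. The two upper points have $v$-coordinates differing by at
most $T$, so their values of $|u|$ add up to more than $T$. The same holds for
the two lower points. Likewise, the values of $|v|$ add up to more than $T$ for
the two left points and for the two right points. Hence
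$\sum_i(|u_i|+|v_i|)>4T$, which is impossible.

In type $G_2$, choose the Euclidean norm for which the roots have lengths $1$
and $\sqrt3$, and let $r_0$ be the value of $r$ on the long roots. An orthogonal
pair consists of a long and a short root, so $\norm a_r\le2r_0|\log a|$. Every
direction is within $30^\circ$ of a long root, so
$|a|_r\ge\frac32r_0|\log a|$. Among four distinct points of the plane, some
three form an angle of at least $90^\circ$. So the largest Euclidean distance
is at least $\sqrt2$ times the smallest. Since $2/\sqrt2<\frac32$, the lemma
follows.
\end{proof}

This completes the proof of Theorem~\ref{th:mix}.

For Corollary~\ref{cor:nonsplit}, invariance of $\varrho$ allows us to assume
$z_1=1$ when estimating a cumulant. Let $T=\max_{i,j}|a_ia_j^{-1}|_r$. We have
$h_i=\pi(a_i)\pi(w_{z_i})f_i$, and by \eqref{eq:translate}
\[
 \norm{\pi(w_{z_i})f_i}_{C^s}\le C(1+T)^{Ns}\norm{f_i}_{C^s}.
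\]
Apply Theorem~\ref{th:cum} with $(1+\epsilon)r$ in place of $r$, where
$\epsilon$ is so small that its hypotheses still hold. The additional factor
$e^{-\epsilon T}$ absorbs $(1+T)^{nNs}$. This proves the cumulant bounds, and
Theorem~\ref{th:mix} was deduced from those alone. \qed

\subsection{Sharpness: proofs of Proposition~\ref{pr:sharp} and Theorem~\ref{th:D}}
Fix a real function $f$ of mean zero with $\norm f_{L^2}=1$ and
$\norm f_{C^m}<\infty$ for all $m$. Such a function is obtained by smoothing a
nonconstant bounded function along $G$.

\begin{proof}[Proof of Proposition~\ref{pr:sharp}]
Take $(a_1,a_2,a_3)=(a_{\cS,-t},1,a_{\cS,t})$, $f_1=f_3=f$ and $f_2=h_1h_3$. As
$t\to\infty$, order-two mixing gives
\[
 \mathfrak b(h_1,h_2,h_3)=\int f_2^2\to1,\qquad
 \Cum(h_1,h_2,h_3)=\int f_2^2-\Big(\int f_2\Big)^2\to1 .
\]
By the Leibniz rule and interpolation, $\norm{f_2}_{H(\cS),C^s}=O(e^{st})$. The
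bound in Theorem~\ref{th:boolean} would be $O(e^{(s-2r(\cS))t})$, which forces
$s\ge2r(\cS)$.

If $\cS=\{\theta\}$ with $\theta$ long, then
$\norm{\Ad(a_{\theta,\pm t})}=O(e^t)$ on all of $\Lie(G)$. So
$\norm{f_2}_{C^s}=O(e^{st})$, while $|a_3a_1^{-1}|_r\ge2r_\theta t$. The bound
in Theorem~\ref{th:cum}(1) therefore forces $s\ge2r_\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:D}]
The lower bound is Theorem~\ref{th:mix}(2).

For the upper bound, note that $\log\Lambda$ contains a lattice of its span.
Choose distinct points $Y_1=0,Y_2,\dots,Y_n$ of this lattice with
$|Y_i|\le Cn^{1/\ell}$. For a positive integer $q$ put $a_i=\exp(qY_i)$. Then
$\min_{i\neq j}|a_ia_j^{-1}|_r\ge cq$, with $c$ independent of $n$. Let
\[
 f_2=\dots=f_n=f,\qquad F=\prod_{i=2}^n\pi(a_i)f,\qquad f_1=F-\int F .
\]
By Theorem~\ref{th:mix}(1), applied to $f^2$ and to $f$,
\[
 \int\prod_{i=1}^n\pi(a_i)f_i=\int F^2-\Big(\int F\Big)^2\longrightarrow1
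 \qquad(q\to\infty).
\]
On the other hand, the Leibniz rule and interpolation give
\[
 \norm{f_1}_{C^s}\le C_{n,f}\max_i\norm{\Ad(a_i^{-1})}^s
 \le C_{n,f}\,e^{Csqn^{1/\ell}}.
\]
So \eqref{eq:deltan} can hold only if $c\delta\le Csn^{1/\ell}$.
\end{proof}

\end{document}
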